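\documentclass[leqno,10pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{proof}{{\bf Proof. }}{\hfill$\Box$\par\bigskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Index}{\operatorname{index}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\Ch}{\operatorname{Ch}}

\title{Berger's conjecture in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

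\maketitle

{\small \tableofcontents}

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold all of whose geodesics are closed. Such a manifold is called a {\em Besse manifold} \cite{Besse}. By a theorem of Wadsley \cite{Wadsley}, the geodesics have a common period, and we scale the metric so that the least common period is $1$. The geodesic flow $\phi_t$ is then an effective action of $S^1=\Rbb/\Zbb$ on the unit tangent bundle $Y$. We say that the metric is {\em Zoll} if this action is free, that is, if all prime geodesics have length $1$.

Berger conjectured that a simply connected Besse manifold is Zoll. Lens spaces show that the fundamental group matters, and Katok's Finsler metrics \cite{Ziller} show that a proof must use the reversibility of the flow. Gromoll and Grove \cite{GG} proved the conjecture for $S^2$. Radeschi and Wilking \cite{RW} proved it for topological spheres of dimension at least $4$. To our knowledge, it has remained open for $S^3$ and for every manifold which is not a sphere. We prove the following result.

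\begin{theo}\label{main}
A Besse manifold which is homotopy equivalent to $S^3$ or to $\CP^2$ is Zoll.
\end{theo}

The rational cohomology ring of a simply connected Besse manifold has one generator \cite[Chapter 7]{Besse}. In dimension $4$, such a manifold is therefore a topological sphere or is homotopy equivalent to $\CP^2$. Together with \cite{GG,RW}, Theorem \ref{main} thus proves Berger's conjecture {\bf for spheres of all dimensions, and for all manifolds of dimension at most four}. We do not settle it for $\CP^q$ with $q\geq 3$, for $\mathbb{HP}^q$ with $q\geq 2$, or for the Cayley plane.

The flow and the reversal $\tau(v)=-v$ generate an action of $O(2)$ on $Y$. The Liouville form $\alpha$ takes the value $1$ on the geodesic vector field, so the de Rham and signature symbols of $\ker\alpha$ are transversally elliptic. Their indices are generalized functions on $O(2)$. We use the description of such an index given by Paradan and Vergne \cite{PV}. They invert the equivariant differential of a Liouville form in the sense of generalized functions, and so write the germ of the index at each group element as a compactly supported integral attached to the fixed points of that element. Here the fixed points have a direct meaning:
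\begin{itemize}
\item a reflection has no fixed point, so the index vanishes on half of $O(2)$;
\item the fixed points of $\phi_\ell$ are the closed geodesics of length $\ell$, so each family of short geodesics contributes its own term on the other half.
\end{itemize}

For $S^3$, Morse theory shows that the short geodesics form disjoint circle bundles $C$ over $S^2$. Let $1/m$ be the length of the geodesics in $C$, and let $e$ be the degree of the bundle. Comparing the two halves of $O(2)$, we obtain
\begin{equation}\label{budget}
8=h^2\int_Y\alpha\wedge(d\alpha)^2+\sum_C\left(4\,\frac{m-1}{m}+\frac{m^2-1}{m^2}\,(he-2m)\right),
\end{equation}
where $2h$ is the mean Morse index over one period. Reversibility makes the terms of this sum so large that there is room for only one of them. We exclude the remaining family by studying its doubled geodesics modulo $2$.

For $\CP^2$, the vanishing on reflections rules out $\tau$-invariant families of codimension two. If the metric is not Zoll, there must then be two families, of Morse indices $1$ and $3$, on which $\tau$ acts with incompatible signs.

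The work closest to ours is \cite{RW}. We use its perfectness and orientability theorems, and we take from it the idea that $\Zbb_2\times\Zbb_2\subset O(2)$ cannot act freely on a homology sphere. The index identities that we need can also be derived from Kawasaki's theorem \cite{Kawasaki}, whose deduction from the transversally elliptic index is due to Vergne \cite{Vergne}. The last step for $S^3$ is related to the work of Uebele \cite{Uebele}, who used symplectic homology modulo $2$ to distinguish the contact manifolds of the following example.

\begin{exam}\label{brieskorn}
{\rm Let us test (\ref{budget}) on the link of
$$z_0^2+z_1^2+z_2^2+z_3^{2m}=0,\qquad m\geq2,$$
with the circle action of weights $(m,m,m,1)$. This is a contact manifold diffeomorphic to $S^2\times S^3$, on which complex conjugation acts freely and reverses the flow. There is one short family, $\{z_3=0\}\simeq\mathbb{RP}^3$, of period $1/m$ and degree $e=2$. We have $h=m+1$ and $\int\alpha\wedge(d\alpha)^2=2/m^2$. The right hand side of (\ref{budget}) is
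$$
\frac{2(m+1)^2}{m^2}+4\,\frac{m-1}{m}+2\,\frac{m^2-1}{m^2}=8 .
$$
So the index alone cannot exclude a single short family. This is the purpose of Subsection \ref{doubling}.}
\end{exam}

\section{The closed geodesics}

From now on, $M$ is a simply connected Besse manifold of dimension $n\geq3$. Then $Y$ is simply connected.

\subsection{Fixed points of the flow}

We have $\tau\phi_t=\phi_{-t}\tau$ and $\tau^*\alpha=-\alpha$. Every reflection of $O(2)$ is conjugate to $\tau$, and therefore has no fixed point in $Y$. On $\xi=\ker\alpha$ we choose a complex structure compatible with $d\alpha$, such that the flow is complex linear and $\tau$ is antilinear.

Let $Y_\ell$ be the fixed point set of $\phi_\ell$. It is equal to $Y$ only when $\ell\in\Zbb$. A connected component $C$ of $Y_\ell$ is a contact submanifold, of dimension $2r+1$ say, with complex normal bundle. The quotient $B_C=C/S^1$ is a compact oriented orbifold. The ring $H^*(B_C;\Qbb)=H^*_{S^1}(C;\Qbb)$ satisfies Poincar\'e duality. The class $u=[d\alpha]$ satisfies $\tau^*u=-u$ and $\int_{B_C}u^r>0$. We write $B=B_Y$.

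\begin{defi}
A component $C$ of $Y_\ell$ is {\em symmetric} if $\tau C=C$.
\end{defi}

We use two theorems of Smith \cite[Chapter III]{Bredon}. First, the total Betti number modulo $p$ of the fixed set of a $\Zbb_p$-action is at most that of the ambient manifold. Second, $\Zbb_2\times\Zbb_2$ cannot act freely on a homology sphere modulo $2$.

\begin{lem}\label{symmetric}
\begin{itemize}
\item[(a)] A symmetric component is not a circle.
\item[(b)] A symmetric component $C$ of dimension $3$ has $\dim H^*(C;\Fbb_2)\geq4$.
\item[(c)] If $\dim H^*(Y;\Fbb_2)=4$, then $Y_{1/2}$ has at most one symmetric component of dimension $3$.
\end{itemize}
\end{lem}

\begin{proof}
On an invariant orbit, $\tau$ would reverse the orientation and have a fixed point. This proves (a).

If (b) fails, $C$ is a homology sphere modulo $2$. Divide $O(2)$ by the kernel of its action on $C$, and let $z$ be the rotation of order two in the quotient. The fixed set of $z$ in $C$ is a finite union of orbits. By Smith's inequality there is at most one such orbit. It would be $\tau$-invariant, so there is none. Thus $\{1,z,\tau,z\tau\}$ acts freely on $C$, which is impossible.

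Part (c) follows from (b) and Smith's inequality.
\end{proof}

\subsection{The energy functional}

Let $\Lambda$ be the space of $H^1$ loops in $M$, with its action of $O(2)$ by reparametrization. We identify $M$ with the set of constant loops. Let $\Lambda^\ell$ be the set of loops of energy at most $\ell^2/2$, and let $\iota_j:\Lambda\to\Lambda$ be the $j$-fold iteration map.

The energy is a Morse--Bott function. Its nonconstant {\em critical manifolds} are the pairs $(C,\ell)$, where $\ell>0$ and $C$ is a component of $Y_\ell$. We denote by $\ind(C,\ell)$ the rank of the negative bundle, and by $\Ocal$ its rational orientation system.

The $j$-th iterate $(C,\ell)^j$ is the critical manifold $(C',j\ell)$ such that $C\subset C'$. The group $\Zbb_j$ acts on the negative bundle of $(C',j\ell)$ restricted to $C$, and its fixed part is the negative bundle of $(C,\ell)$.

We put
$$\Hcal^k=H^k_{S^1}(\Lambda,M;\Qbb).$$
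This space, with its action of $\tau$, depends only on the homotopy type of $M$. We need the following known results.

\begin{itemize}
\item $\mathbf{[M1]}$ (Wilking \cite{Wilking}). We have $\ind(C,\ell)\equiv n-1$ modulo $2$.

\item $\mathbf{[M2]}$ (Radeschi--Wilking \cite{RW}). The energy is perfect for the rational $S^1$-equivariant cohomology of the pair $(\Lambda,M)$. In other words, the graded space associated to the energy filtration of $\Hcal^k$ is
$$\bigoplus_{(C,\ell)}H^{k-\ind(C,\ell)}_{S^1}(C;\Ocal).$$
If $M$ is spin, all negative bundles are orientable.

\item $\mathbf{[M3]}$ (Bott \cite{Bott}; see \cite[Chapter 10]{Long}). If $\mu=\lim_j\frac1j\ind\big((C,\ell)^j\big)$ is the mean index, then
$$\mu-(n-1)\leq\ind(C,\ell)\leq\mu+n-\dim C.$$
\end{itemize}

The energy filtration is stable under $\tau$. Hence the direct sum in $\mathbf{[M2]}$ is isomorphic to $\Hcal^k$ as a representation of $\tau$.

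\subsection{The mean index}

\begin{lem}\label{mean}
There is an integer $h$ with the following properties.
\begin{itemize}
\item[(a)] The line bundle $\det\xi$ is equivariantly trivial of weight $h$, and $c_1(\xi)=hu$ in $H^2(B;\Rbb)$.
\item[(b)] The mean index of $(C,\ell)$ is $2h\ell$.
\end{itemize}
\end{lem}

\begin{proof}
The vertical subbundle of $\xi$ is Lagrangian and oriented, so it defines a unit section $\Omega$ of $\det\xi$. Write $d\phi_t\,\Omega(v)=f(t,v)\,\Omega(\phi_tv)$, and let $h$ be the degree of $t\mapsto f(t,v)$. Then $f(t,v)e^{-2i\pi ht}$ is the exponential of a cocycle for $S^1$, and averaging shows that this cocycle is a coboundary. After a change of trivialization, the flow thus acts by $e^{2i\pi ht}$. The connection $d-2i\pi h\alpha$ descends to $B$, and its Chern form is $h\,d\alpha$. This proves (a).

The number of conjugate points along a geodesic segment is the Maslov index of the image of the vertical subspace under the flow. It differs by a bounded amount from the winding number of $f^2$. Part (b) follows from the Morse index theorem.
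\end{proof}

\section{The index on $O(2)$}

\subsection{Two transversally elliptic symbols}

Let $C$ be a symmetric component, possibly equal to $Y$, and put $\xi_C=\xi\cap TC$. A covector of $C$ acts on $\wedge\xi_C^*\otimes\Cbb$ by Clifford multiplication by its restriction to $\xi_C$. With the grading by parity, this defines an $O(2)$-equivariant symbol $\sigma_{\rm eul}$. If $\dim C=5$, then $O(2)$ preserves the orientation of $\xi_C$, and the grading by the Hodge star defines a second symbol $\sigma_{\rm sig}$.

Both symbols are invertible outside the line bundle $\Rbb\alpha$. A nonzero multiple of $\alpha$ is never conormal to an orbit, so both are transversally elliptic. Their indices are generalized functions on $O(2)$ \cite{Atiyah}.

The $S^1$-invariant parts of these indices are the indices of the de Rham and signature operators of the orbifold $B_C$ \cite{Atiyah,Vergne}. They are the virtual spaces
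\begin{equation}\label{virtual}
H^{\rm even}(B_C)-H^{\rm odd}(B_C)\qquad\hbox{and}\qquad H^+(B_C)-H^-(B_C),
\end{equation}
where $H^\pm$ are the self-dual and anti-self-dual parts of $H^2$. So the mean value of the index over the rotations is the dimension of (\ref{virtual}). Its mean value over the reflections is the trace of $\tau$ on (\ref{virtual}).

Let $\omega$ be the Liouville form of a cotangent bundle with a group action, and let $D$ be the equivariant differential. Let $\chi$ be an invariant cut-off function equal to $1$ near the covectors conormal to the orbits. Paradan and Vergne introduce the closed equivariant form with generalized coefficients
$$
\Par(\omega)(X)=\chi-i\,d\chi\wedge\omega\int_0^\infty e^{itD\omega(X)}\,dt .
$$

\begin{theo}[{\cite[Sections 3 and 4]{PV}}]\label{PVformula}
Let a compact Lie group act on a compact manifold $C$, and let $\sigma$ be a transversally elliptic symbol. Let $g$ be a group element, with fixed point set $C(g)$. For small $X$ in the Lie algebra of the centralizer of $g$,
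$$
\Index(\sigma)(ge^X)=\int_{T^*C(g)}\Lambda_g(X)\,\Ch(\sigma,g)(X)\,\Par(\omega)(X).
$$
Here $\Lambda_g$ is the usual factor formed from $\widehat A(C(g))^2$ and the normal bundle, and $\Ch(\sigma,g)$ is the Chern character with support. The integrand is compactly supported.
\end{theo}

\subsection{Reflections}

\begin{prop}\label{reflections}
Let $C$ be a symmetric component. The Lefschetz number of $\tau$ on $H^*(B_C;\Qbb)$ is zero. If $\dim C=5$, then $\tau$ has the same trace on $H^+(B_C)$ and on $H^-(B_C)$.
\end{prop}

\begin{proof}
If $g$ is a reflection, $C(g)$ is empty. By Theorem \ref{PVformula}, both indices vanish near $g$. Their mean values over the reflections are therefore zero.
\end{proof}

\subsection{Rotations}

Take $C=Y$ and $g=\phi_\ell$. On the support $\Rbb\alpha$ of our symbols, $\omega$ is a multiple of $\alpha$. When we integrate along the fibres of $T^*Y_\ell$, the two half-lines of $\Rbb\alpha$ together produce the form
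$$
\alpha\int_{\Rbb}e^{itD\alpha(X)}\,dt .
$$
This computation is carried out in \cite[Section 5.2]{PV} and \cite{Fitzpatrick}. If we use connections which descend to $B$, the other characteristic forms do not depend on $X$. The result is
\begin{equation}\label{germ}
\Index(\sigma)(\phi_{\ell+X})=\sum_{k\geq0}\frac{c^k}{k!}\,\delta^{(k)}(X)\int_{Y_\ell}\alpha\wedge(d\alpha)^k\wedge\kappa_\ell .
\end{equation}
Here $c=\pm(2i\pi)^{-1}$, according to sign conventions. The form $\kappa_\ell$ is the Atiyah--Segal--Singer integrand \cite{AS} of the symbol, for the action of $\phi_\ell$ on $\xi|_{Y_\ell}$. Only the terms with $k=0$ survive when we integrate over the circle. The mean value over the rotations is thus
\begin{equation}\label{meanvalue}
\sum_{\ell\in\Rbb/\Zbb}\int_{Y_\ell}\alpha\wedge\kappa_\ell ,
\end{equation}
which is the formula of \cite{Kawasaki,Vergne}.

\begin{prop}\label{rotations}
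Let $n=3$. Assume that the points of $Y$ with nontrivial isotropy form a disjoint union of components $C$ of dimension $3$. Assume that each $C$ has constant isotropy $\Zbb_m$, and is a circle bundle over $S^2$, of degree $e>0$. Then the right hand side of (\ref{budget}) is equal to $2\chi(B)+3\sign(B)$.
\end{prop}

\begin{proof}
The fibres of $C\to S^2$ have length $1/m$, so $\int_{B_C}u=e/m$. Let $\nu$ be the integral over $B_C$ of the Chern form of the normal bundle of $C$. Lemma \ref{mean}(a) gives
$$\nu=\frac{he}{m}-2 .$$

For $\ell=0$, the top-degree part of $\kappa_\ell$ is $c_2(\xi)$ for $\sigma_{\rm eul}$, and $\frac13(c_1(\xi)^2-2c_2(\xi))$ for $\sigma_{\rm sig}$.

A component $C$ occurs in (\ref{meanvalue}) for $m-1$ nonzero values of $\ell$. The corresponding normal rotation angles $\vartheta$ run through the nonzero multiples of $2\pi/m$, because the action is effective. For $\sigma_{\rm eul}$, the degree two part of $\kappa_\ell$ is the Euler form of $B_C$. For $\sigma_{\rm sig}$, it is $\sin^{-2}(\vartheta/2)$ times the Chern form of the normal bundle \cite[Section 6]{AS}. Integration of $\alpha$ along the fibres gives a factor $1/m$. Since $\sum_{k=1}^{m-1}\sin^{-2}(k\pi/m)=(m^2-1)/3$, we get
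\begin{eqnarray*}
\chi(B)&=&\int_Y\alpha\wedge c_2(\xi)+\sum_C2\,\frac{m-1}{m},\\
3\sign(B)&=&\int_Y\alpha\wedge\big(c_1(\xi)^2-2c_2(\xi)\big)+\sum_C\frac{m^2-1}{m}\,\nu .
\end{eqnarray*}
Add twice the first line to the second, and use $c_1(\xi)=hu$.
\end{proof}

\section{The three-sphere}

\begin{theo}\label{sphere}
A Besse manifold homotopy equivalent to $S^3$ is Zoll.
\end{theo}

The proof takes up the whole of this section. We have $Y\simeq S^2\times S^3$. By the Gysin sequence, the even Betti numbers of $B$ are $1,2,1$ and the odd ones vanish.

For the round metric, the critical manifolds are the $(Y,k)$ with $k\geq1$, and $(Y,k)$ has index $4k-2$. Therefore
\begin{equation}\label{series}
\sum_k\dim\Hcal^k\,t^k=\frac{t^2(1+t^2)^2}{1-t^4}=(1+t^2)\,\frac{t^2}{1-t^2}.
\end{equation}

\subsection{The short families}

Return to the given metric. By $\mathbf{[M1]}$ and $\mathbf{[M2]}$, all indices are even and all negative bundles are orientable. By (\ref{series}), no $B_C$ has odd cohomology. In particular, $B_C$ is a sphere when $\dim C=3$. Put
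$$
P(t)=\sum_{\dim C=1}t^{\ind(C,\ell)},\qquad
S(t)=\sum_{\dim C=3}t^{\ind(C,\ell)}+(1+t^2)\sum_{k\geq1}t^{\ind(Y,k)} .
$$

\begin{lem}\label{count}
We have $P=0$ and $S=t^2+t^4+t^6+\cdots$.
\end{lem}

\begin{proof}
Perfectness gives
$$P+(1+t^2)\Big(S-\frac{t^2}{1-t^2}\Big)=0 .$$
By Lemma \ref{symmetric}(a), $\tau$ arranges the circles in pairs of equal index. So the coefficients of $P$ are even, and $S\equiv t^2/(1-t^2)$ modulo $2$. It follows that $S-t^2/(1-t^2)$ has nonnegative coefficients. The same is true of $P$, so both vanish.
\end{proof}

\begin{prop}\label{families}
The assumptions of Proposition \ref{rotations} hold. Each of the components $C$ is symmetric, its degree $e$ is even, and $h>m$.
\end{prop}

\begin{proof}
Let $v\in Y$ have isotropy $\Zbb_m$ with $m\geq2$, and let $C$ be the component of $Y_{1/m}$ through $v$. Since $P=0$, it has dimension $3$.

Suppose that $v'\in C$ has a larger isotropy group $\Zbb_{m'}$. The component of $Y_{1/m'}$ through $v'$ is contained in $C$ and has dimension $3$. So it equals $C$ and contains $v$, which is absurd. Hence the isotropy is constant on $C$, and $C$ is a circle bundle over $S^2$. Two such components are equal or disjoint.

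By Lemma \ref{count}, two distinct critical manifolds of dimension $3$ have distinct indices. Thus $\tau C=C$. Since $H_1(C;\Zbb)=\Zbb/e\Zbb$, Lemma \ref{symmetric}(b) shows that $e$ is even.

By $\mathbf{[M3]}$ and Lemmas \ref{mean} and \ref{count}, we have $2h/m\geq\ind(C,1/m)\geq2$. The map $\phi_{1/m}$ acts on $\det\xi|_C$ by $e^{2i\pi h/m}$. This is also its action on the normal line of $C$, which is nontrivial. So $h\neq m$.
\end{proof}

\subsection{There is at most one short family}

By Proposition \ref{reflections}, the trace of $\tau$ on the two-dimensional space $H^2(B)$ is $-2$. Thus $\tau=-1$ on $H^2(B)$. The second part of the same proposition now gives $\sign(B)=0$. Since $\chi(B)=4$, Proposition \ref{rotations} proves (\ref{budget}).

\begin{prop}\label{one}
The sum in (\ref{budget}) has at most one term.
\end{prop}

\begin{proof}
Suppose that it has at least two. By Lemma \ref{symmetric}(c), at most one family has $m=2$. So some family has $m\geq3$, and $h\geq4$.

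For each family, Proposition \ref{families} gives $he-2m\geq2(h-m)\geq2$. If $m\geq3$, its term in (\ref{budget}) is at least
$$6-\frac4m-\frac2{m^2}>4 .$$
If $m=2$, then $he-2m\geq4$, and its term is at least $5$. The volume term is positive, so the right hand side of (\ref{budget}) exceeds $8$. This is a contradiction.
\end{proof}

\subsection{Doubling the shortest geodesics}\label{doubling}

Suppose that the metric is not Zoll. Then there is exactly one short family $C$, of period $1/m$. The critical manifolds are the iterates $(C,1/m)^j$ with $j\geq1$. Let $i_j$ be their indices, and put $\mu=2h/m>2$. By $\mathbf{[M3]}$,
$$i_j\leq j\mu<(j+1)\mu-2\leq i_{j+1}.$$
Lemma \ref{count} then gives
$$i_1=2,\qquad i_2=4,\qquad i_j\geq6\quad\hbox{for }j\geq3 .$$

In the rest of this subsection, cohomology has coefficients in $\Fbb_2$, and $u$ denotes the generator of $H^2(BS^1)$.

The round metric shows that $H^2_{S^1}(\Lambda,M)$ has a single nonzero element $U$. It also identifies $H^4_{S^1}(\Lambda,M)$ with $H^2(S^2\times S^2)$, and $uU$ with the Euler class of the circle bundle $T^1S^3\to S^2\times S^2$. The total space of this bundle is simply connected, so its Euler class is primitive. Therefore
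\begin{equation}\label{nonzero}
uU\neq0 .
\end{equation}

Fix a geodesic $\gamma$ in $(C,1/m)$, and let $G=\{\pm1\}\subset S^1$. Let $D^4\subset\Lambda$ be a small $G$-invariant negative disc centred at $\iota_2\gamma$. Its $G$-fixed part is a disc $D^2$, because $i_1=2$. Choose $\ell\in(1/m,2/m)$ so close to $2/m$ that $\partial D^4\subset A:=\Lambda^\ell$.

The circle acts freely on $(C,1/m)$, so
$$H^*_{S^1}(A,M)=H^{*-2}(S^2).$$
On this space, $u$ acts by the Euler class of $C\to S^2$, which is zero because $e$ is even. Hence $uU$ is the image of a class $U'\in H^4_{S^1}(\Lambda,A)$, and $U'\neq0$ by (\ref{nonzero}). Since $i_2=4$ and $i_j\geq6$ for $j\geq3$, the group $H^4_{S^1}(\Lambda,A)$ is generated by the Thom class of $(C,1/m)^2$. So $U'$ restricts to the generator of $H^4_G(D^4,\partial D^4)$.

We now restrict to the fixed points of $G$. Write $H^*(BG)=\Fbb_2[x]$. We have $\Lambda^G=\iota_2\Lambda$ and $A^G=\iota_2\Lambda^{\ell/2}$. As $\ell/2<1/m$, the space $A^G$ deformation retracts onto $M$. Thus
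\begin{equation}\label{fixed}
H^*_G(\Lambda^G,A^G)=H^*_G(\Lambda^G,M)=H^*(\Lambda,M)[x],
\end{equation}
and $U'$ and $uU$ have the same image in this space. We compute this image in two ways.

\begin{itemize}
\item The restriction of $U'$ to $(D^2,\partial D^2)$ is the generator multiplied by the $G$-equivariant Euler class of the normal plane. That Euler class is $x^2$. So the image of $U'$ in (\ref{fixed}) is not zero.

\item The pair $(\Lambda,M)$ is $1$-connected, so the image of $U$ in (\ref{fixed}) is the ordinary class $\iota_2^*U\in H^2(\Lambda,M)$. We have $H_2(\Lambda,M;\Zbb)=\pi_2(\Omega M)$, and doubling of loops acts on this group by multiplication by $2$. So $\iota_2^*U=0$, and the image of $uU$ in (\ref{fixed}) is zero.
\end{itemize}

This contradiction proves Theorem \ref{sphere}.

\section{The complex projective plane}

\begin{theo}\label{plane}
A Besse manifold homotopy equivalent to $\CP^2$ is Zoll.
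\end{theo}

The proof takes up the whole of this section. The Euler characteristic of $M$ is $3$. So the integral cohomology of $Y$ is $\Zbb$ in degrees $0,2,5,7$, is $\Zbb/3\Zbb$ in degree $4$, and vanishes otherwise. Hence $\dim H^*(Y;\Fbb_p)\leq6$ for every prime $p$, and $\dim H^*(Y;\Fbb_2)=4$.

The involution $\tau$ acts trivially on $H^2(Y)=H^2(M)$. By the Gysin sequence, $H^2(B;\Qbb)$ has a basis $u,a$ with $\tau^*a=a$. The same sequence shows that multiplication by $u$ is an isomorphism from $H^2(B;\Qbb)$ to $H^4(B;\Qbb)$.

\subsection{Symmetric components}

\begin{prop}\label{three}
Every symmetric component $C\neq Y$ has dimension $3$.
\end{prop}

\begin{proof}
By Lemma \ref{symmetric}(a), it is enough to exclude $\dim C=5$. In that case $C$ is a component of $Y_{1/p}$ for some prime $p$. Smith's inequality and Poincar\'e duality give, for rational Betti numbers,
\begin{equation}\label{betti}
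b_1(C)+b_2(C)\leq2 .
\end{equation}

The involution $\tau$ reverses the normal orientation of $B_C$ in $B$. So the Poincar\'e dual of $B_C$ is a multiple of $u$, and this multiple is nonzero since $\int_{B_C}u^2>0$. A class in $H^2(B)$ which vanishes on $B_C$ is therefore killed by $u$, and so is zero. Thus $u$ and $a$ are independent in $H^2(B_C)$.

The Gysin sequence of $C$ gives $b_1(C)=b_1(B_C)$ and
$$b_2(C)=b_2(B_C)-1+\dim\ker\big(u:H^1(B_C)\to H^3(B_C)\big).$$
So $b_2(C)\geq1$, and $b_1(C)\leq1$ by (\ref{betti}).

Suppose that $H^1(B_C)$ is spanned by a class $\beta\neq0$. Since $\beta^2=0$, Poincar\'e duality gives $u\beta=0$. Then $b_2(C)\geq2$, which contradicts (\ref{betti}).

Hence $b_1(B_C)=0$ and $b_2(B_C)\leq3$. On $H^2(B_C)$, the involution $\tau$ has both eigenvalues $1$ and $-1$, so its trace is at least $-1$. It acts trivially on $H^0$ and $H^4$. Its Lefschetz number is then positive, which contradicts Proposition \ref{reflections}.
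\end{proof}

\subsection{Two signs}

Let $(C,\ell)$ be a symmetric critical manifold with orientable negative bundle. Let $o(C,\ell)=\pm1$ be the sign by which $\tau$ acts on the Thom class. The index is odd by $\mathbf{[M1]}$, so we may put
$$
\theta(C,\ell)=(-1)^{(\ind(C,\ell)-1)/2}\,o(C,\ell).
$$

\begin{lem}\label{odd}
Let $(C,\ell)$ be symmetric and let $j$ be odd. If the negative bundle of $(C,\ell)^j$ is orientable, then so is that of $(C,\ell)$, and $\theta\big((C,\ell)^j\big)=\theta(C,\ell)$.
\end{lem}

\begin{proof}
Restrict the negative bundle of the iterate to $C$. It is the sum of the negative bundle of $(C,\ell)$ and of a bundle $V$ on which the generator of $\Zbb_j$ has no real eigenvalue. The eigenvalues with positive imaginary part define a complex structure on $V$. Since $\tau$ conjugates the generator to its inverse, $\tau$ is antilinear on $V$. It therefore multiplies the orientation of $V$ by $(-1)^{{\rm rank}_\Cbb V}$. Finally, $2\,{\rm rank}_\Cbb V$ is the difference of the two indices.
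\end{proof}

The second sign comes from $\pi_1(\Lambda)=\pi_2(M)=\Zbb$. The universal cover of $\Lambda$ is the space of loops together with a homotopy class of spanning discs. Let $\widehat\Lambda$ be its quotient by $2\Zbb$. This is a double cover of $\Lambda$, on which $O(2)$ acts through the linear maps of the disc. Let $\Lcal$ be the associated equivariant rational local system of rank one.

The map $\iota_j$ lifts to the covers, by composing the spanning disc with $z\mapsto z^j$. This lift commutes with $\tau$ and multiplies deck transformations by $j$. Hence $\iota_j^*\Lcal=\Lcal^{\otimes j}$, compatibly with $\tau$.

\begin{lem}\label{trivial}
The cover $\widehat\Lambda$ is trivial over every critical manifold.
\end{lem}

\begin{proof}
Let $w$ generate $H^1(\Lambda;\Zbb)$, so that $\iota_j^*w=jw$. Some iterate of $(C,\ell)$ is of the form $(Y,k)$, and $Y$ is simply connected. So a nonzero multiple of $w|_C$ vanishes. As $H^1(C;\Zbb)$ is torsion free, $w|_C=0$.
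\end{proof}

Over a critical manifold, the connected group $S^1$ preserves each of the two sheets. If $(C,\ell)$ is symmetric, put $\varepsilon(C,\ell)=1$ when $\tau$ preserves the sheets, and $\varepsilon(C,\ell)=-1$ when it exchanges them. Then
\begin{equation}\label{power}
\varepsilon\big((C,\ell)^j\big)=\varepsilon(C,\ell)^j .
\end{equation}

\subsection{The lowest critical manifolds}

Put $\Hcal^k_\Lcal=H^k_{S^1}(\Lambda,M;\Lcal)$. We first compute with the Fubini--Study metric. Its critical manifolds are the $(Y,k)$, of index $4k-3$. The quotient $B$ is the flag manifold of $\Cbb^3$, which has only even cohomology. So $\Hcal^*$ is concentrated in odd degrees.

The negative line of a prime geodesic $\gamma$ is spanned by $J\dot\gamma$, where $J$ is the complex structure of $\CP^2$. So $o(Y,1)=-1$. The geodesic $\gamma$ is an equator of a projective line, and the hemisphere on its left defines a section of $\widehat\Lambda$ over $(Y,1)$. Reversal exchanges left and right, and the two hemispheres differ by a generator of $\pi_2(M)$. So $\varepsilon(Y,1)=-1$. We obtain the following eigenvalues of $\tau$:
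\begin{equation}\label{table}
\begin{array}{c|c|c|c}
\Hcal^1&\Hcal^3&\Hcal^1_\Lcal&\Hcal^3_\Lcal\\ \hline
-1&1,\,-1&1&-1,\,1
\end{array}
\end{equation}

Now return to the given metric. By $\mathbf{[M2]}$, each critical manifold contributes to $\Hcal^*$ in odd degrees only. By Lemma \ref{trivial}, it contributes the same vector spaces when the coefficients are $\Lcal$. The Morse spectral sequence for $\Hcal^*_\Lcal$ therefore degenerates as well. On the contribution of a symmetric critical manifold, the action of $\tau$ is multiplied by $\varepsilon$.

\begin{prop}\label{pair}
Suppose that the metric is not Zoll. Then there are two symmetric critical manifolds $(C_1,\ell_1)$ and $(C_2,\ell_2)$, with orientable negative bundles, such that
$$
\varepsilon(C_1,\ell_1)=\varepsilon(C_2,\ell_2)=-1,\qquad\theta(C_1,\ell_1)=-1,\qquad\theta(C_2,\ell_2)=1 .
$$
\end{prop}

\begin{proof}
Since $\dim\Hcal^1=1$, there is exactly one critical manifold $(C_1,\ell_1)$ of index $1$ with orientable negative bundle. By uniqueness it is symmetric. By (\ref{table}), it has $o=-1$ and $o\varepsilon=1$. So $\theta=\varepsilon=-1$.

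We claim that $C_1\neq Y$. As the metric is not Zoll, there is a critical manifold $(C,1/m)$ with $m\geq2$. If $C_1=Y$, then $\ell_1$ is an integer, and $(C_1,\ell_1)$ is an iterate of $(C,1/m)$. The index of $(C,1/m)$ is then odd and at most $1$. So its negative bundle is the restriction of that of $(C_1,\ell_1)$, and is orientable. This contradicts uniqueness.

By Proposition \ref{three}, $\dim C_1=3$. The space $H^2(B_{C_1})$ is spanned by $u$. It contributes a line on which $\tau=1$ to $\Hcal^3$, and a line on which $\tau=-1$ to $\Hcal^3_\Lcal$.

The rest of $\Hcal^3$ is one-dimensional. It comes from a single further critical manifold $(C_2,\ell_2)$, which is therefore symmetric. Its index is $1$ or $3$.

If the index were $1$, the negative bundle would not be orientable. Then $C_2\neq Y$, so $\dim C_2=3$ by Proposition \ref{three}. In that case $H^2_{S^1}(C_2;\Ocal)$ is dual to $H^0_{S^1}(C_2;\Ocal)=0$, and there is no contribution to $\Hcal^3$.

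So the index is $3$, the negative bundle is orientable, and the contribution is the Thom class. By (\ref{table}), we have $o=-1$ and $o\varepsilon=1$. Hence $\theta=1$ and $\varepsilon=-1$.
\end{proof}

\subsection{End of the proof}

Suppose that the metric is not Zoll, and take the two critical manifolds of Proposition \ref{pair}. The lengths $\ell_i$ are rational. Write $\ell_i=k_i/m_i$ in lowest terms. If $m_i$ is even, then $\phi_{1/2}$ is a power of $\phi_{\ell_i}$, so $C_i$ lies in a symmetric component of $Y_{1/2}$. We distinguish two cases.

\medskip

$\bullet$ {\em The set $Y_{1/2}$ has no symmetric component.} Then $m_1$ and $m_2$ are odd. We have
$$(C_i,\ell_i)^{m_i}=(Y,k_i)=(Y,1)^{k_i}.$$
By (\ref{power}), $\varepsilon(Y,1)^{k_i}=-1$, so $k_1$ and $k_2$ are odd. Hence $(Y,k_1k_2)$ is an odd iterate of both $(C_1,\ell_1)$ and $(C_2,\ell_2)$. Its negative bundle is orientable because $Y$ is simply connected. Lemma \ref{odd} gives $\theta(C_1,\ell_1)=\theta(C_2,\ell_2)$.

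\medskip

$\bullet$ {\em The set $Y_{1/2}$ has a symmetric component $F$.} By Proposition \ref{three} and Lemma \ref{symmetric}(c), $F$ has dimension $3$ and is unique. Since $(Y,1)=(F,1/2)^2$, formula (\ref{power}) gives $\varepsilon(Y,k)=1$ for every $k$. As $(C_i,\ell_i)^{m_i}=(Y,k_i)$ and $\varepsilon(C_i,\ell_i)=-1$, both $m_i$ are even. So $C_i\subset F$, and $C_i=F$ by Lemma \ref{symmetric}(a).

Let $1/m$ be the least period of the flow on $F$. Then $m$ is even, so $F$ is a component of $Y_{1/m}$. We have $(C_i,\ell_i)=(F,1/m)^{j_i}$ for some integers $j_i$, and these are odd by (\ref{power}). Lemma \ref{odd} gives
$$\theta(C_1,\ell_1)=\theta(F,1/m)=\theta(C_2,\ell_2).$$

\medskip

In both cases we have contradicted Proposition \ref{pair}. This proves Theorem \ref{plane}, and with it Theorem \ref{main}.

\section{An example without reversal}

Let $m_1,m_2\geq2$ be coprime. Consider the link of $z_1z_2=z_3z_4$, with the circle action of weights $(m_1,m_2,m_1,m_2)$. This is a periodic Reeb flow on the unit tangent bundle of $S^3$. When $m_1/m_2$ is close to $1$, it is the geodesic flow of one of Katok's Finsler metrics \cite{Ziller}.

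There are two short families, $\{z_2=z_4=0\}$ and $\{z_1=z_3=0\}$. Both are $3$-spheres, so $e=1$. We have $h=m_1+m_2$ and $\int\alpha\wedge(d\alpha)^2=h/(m_1m_2)^2$. The right hand side of (\ref{budget}) is
$$
8+\frac{h}{(m_1m_2)^2}\Big(h^2-(m_1+m_2)^2\Big)=8 .
$$
The identity has room for two families here because $he-2m$ is negative for one of them. For a Riemannian metric, the reversal forces $e$ to be even and this number to be positive, as we used in Proposition \ref{one}.

{\small
\begin{thebibliography}{99}

\bibitem{Atiyah} M.~F. Atiyah, {\em Elliptic operators and compact groups}, Lecture Notes in Math. 401, Springer, 1974.

\bibitem{AS} M.~F. Atiyah and I.~M. Singer, The index of elliptic operators III, {\em Ann. of Math.} 87 (1968), 546--604.

\bibitem{Besse} A.~L. Besse, {\em Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{Bott} R. Bott, On the iteration of closed geodesics and the Sturm intersection theory, {\em Comm. Pure Appl. Math.} 9 (1956), 171--206.

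\bibitem{Bredon} G.~E. Bredon, {\em Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Fitzpatrick} S. Fitzpatrick, An equivariant index formula in contact geometry, {\em Math. Res. Lett.} 16 (2009), 375--394.

\bibitem{GG} D. Gromoll and K. Grove, On metrics on $S^2$ all of whose geodesics are closed, {\em Invent. Math.} 65 (1981), 175--177.

\bibitem{Kawasaki} T. Kawasaki, The signature theorem for $V$-manifolds, {\em Topology} 17 (1978), 75--83.

\bibitem{Long} Y. Long, {\em Index theory for symplectic paths with applications}, Progress in Math. 207, Birkh\"auser, 2002.

\bibitem{PV} P.-E. Paradan and M. Vergne, Index of transversally elliptic operators, {\em Ast\'erisque} 328 (2009), 297--338. Section numbers refer to the arXiv version of April 2008.

\bibitem{RW} M. Radeschi and B. Wilking, On the Berger conjecture for manifolds all of whose geodesics are closed, {\em Invent. Math.} 210 (2017), 911--962.

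\bibitem{Uebele} P. Uebele, Symplectic homology of some Brieskorn manifolds, {\em Math. Z.} 283 (2016), 243--274.

\bibitem{Vergne} M. Vergne, Equivariant index formulas for orbifolds, {\em Duke Math. J.} 82 (1996), 637--652.

\bibitem{Wadsley} A.~W. Wadsley, Geodesic foliations by circles, {\em J. Differential Geom.} 10 (1975), 541--549.

\bibitem{Wilking} B. Wilking, Index parity of closed geodesics and rigidity of Hopf fibrations, {\em Invent. Math.} 144 (2001), 281--295.

\bibitem{Ziller} W. Ziller, Geometry of the Katok examples, {\em Ergodic Theory Dynam. Systems} 3 (1983), 135--157.

\end{thebibliography}
}

\end{document}
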